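\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\X}{\mathcal X}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathbb B}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[II$_1$ factors of finite rank]{Tensor product decompositions of II$_1$ factors of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

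\begin{abstract}
We introduce a rank for tracial von Neumann algebras and show that its finiteness forces rigidity of tensor product decompositions. If $\Gamma$ is an icc group which is properly proximal or has property (T), and $L(\Gamma)$ has finite rank, then every tensor product decomposition of $L(\Gamma)$ comes from a direct product decomposition of $\Gamma$. The rank is finite whenever $L(\Gamma)$ embeds into a crossed product of an amenable algebra by a discrete subgroup of a product of real linear groups, automorphism groups of affine buildings and bi-exact groups. No linearity, Zariski density, finite covolume or weak amenability is required. The theorem covers all icc property (T) linear groups over global fields, and the cocompact lattices of exotic affine buildings. We also prove that an arbitrary full II$_1$ factor of rank $r$ has at most $2^r$ tensor product decompositions.
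\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and statement of results}
A II$_1$ factor is {\it prime} if it cannot be written as a tensor product of two II$_1$ factors. The first examples are due to Popa \cite{Po83} and, in the separable case, to Ge \cite{Ge98}. Ozawa proved primeness for the factors of icc hyperbolic groups \cite{Oz04}, and Ozawa and Popa showed that tensor products of these factors have a unique prime factorization \cite{OP04}.

For group factors, primeness and unique factorization are two aspects of one question. Call an icc group $\Gamma$ {\bf tensor rigid} if for every decomposition $L(\Gamma)=P_1\ot P_2$ into II$_1$ factors there are a decomposition $\Gamma=\Gamma_1\times\Gamma_2$, a number $t>0$ and a unitary $u\in L(\Gamma)$ with
$$P_1^t=uL(\Gamma_1)u^*\qquad\text{and}\qquad P_2^{1/t}=uL(\Gamma_2)u^*.$$
Which groups are tensor rigid? Drimbe, Hoff and Ioana proved that the icc groups measure equivalent to products of non-elementary hyperbolic groups are \cite{DHI19}. They deduced primeness for irreducible lattices in products of rank one simple Lie groups, and left open the case of simple factors of higher rank (see also \cite[Problem V]{Io18}). Their proof rests on the relative strong solidity theorem of Popa and Vaes \cite{PV14}, hence on negative curvature and weak amenability.

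Negative curvature is also behind the recent results on exact acylindrically hyperbolic groups \cite{Ch26} and on twisted products of bi-exact groups \cite{CN26}. In higher rank, the recent preprint \cite{OAI26} classifies the finite index correspondences of the factors of property (T) lattices over local fields of characteristic zero. As it allows reducible lattices, it controls the partial flips of $L(\Gamma)\ot L(\Gamma)$, and we claim no novelty for those lattices.

We show here that tensor rigidity follows from a finiteness condition which passes to arbitrary von Neumann subalgebras. Our first result is the concrete form of this principle.

\begin{main}\label{A}
Let $\Gamma\in\mathscr F$ be an icc group which is properly proximal or has property {\rm (T)}. Then $\Gamma$ is tensor rigid. In particular, $L(\Gamma)$ is prime if and only if $\Gamma$ is not a direct product of two non-trivial groups.
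\end{main}

Proper proximality was introduced in \cite{BIP21} and is recalled in Section \ref{SS:full}. The class $\mathscr F$ is the following.

\begin{definition}\label{F}
A {\bf model group} is a discrete subgroup $\Lambda$ of a product $G_1\times\dots\times G_n$, where each $G_i$ is of one of three kinds:
\begin{enumerate}
\item $\mathrm{SL}_{r_i+1}(\mathbb R)$;
\item the automorphism group of a thick, regular, locally finite, irreducible affine building of dimension $r_i$;
\item a countable bi-exact group, in which case we put $r_i=1$.
\end{enumerate}
We call $r_1+\dots+r_n$ the {\bf depth} of $\Lambda$. A countable group $\Gamma$ belongs to $\mathscr F$ if $L(\Gamma)$ embeds into a corner of a cocycle crossed product $B\rtimes\Lambda$, where $\Lambda$ is a model group and $B$ is an amenable tracial von Neumann algebra.
\end{definition}

Thus $\mathscr F$ is stable under taking subgroups. It contains the groups measure equivalent to a model group, and the extensions of model groups with amenable kernel. Theorem \ref{A} therefore includes the tensor rigidity theorem of \cite{DHI19} and the lattices in semisimple groups. However, it imposes no condition on the position of $L(\Gamma)$ inside $B\rtimes\Lambda$, nor on that of $\Lambda$ inside $G_1\times\dots\times G_n$.

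\begin{mcor}\label{B}
An icc group $\Gamma$ is tensor rigid in each of the following cases.
\begin{enumerate}
\item $\Gamma$ is a property {\rm (T)} subgroup of $\mathrm{GL}_d(K)$, where $K$ is a global field.
\item $\Gamma$ acts properly and cocompactly on a building as in Definition \ref{F}(2). In this case $L(\Gamma)$ is prime.
\item $\Gamma$ is measure equivalent to a finite product of groups, each of which is non-amenable and bi-exact, or as in (2), or a lattice in a connected non-compact simple Lie group with trivial center.
\end{enumerate}
\end{mcor}

\begin{remark}
In (1) the amenable radical may be infinite. For instance, the factor of
$$(\mathbb Z^n\otimes\mathbb Z^m)\rtimes(\mathrm{SL}_n(\mathbb Z)\times\mathrm{SL}_m(\mathbb Z)),\qquad n,m\geq 3\text{ odd},$$
is prime, because any two non-trivial normal subgroups of this group intersect non-trivially. Part (2) includes the lattices of $\widetilde A_2$-buildings which are not Bruhat--Tits. These groups have no linear representation with infinite image \cite{BCL19}.
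\end{remark}

The finiteness condition behind Theorem \ref{A} is intrinsic to the von Neumann algebra.

\begin{definition}\label{rank}
A tracial von Neumann algebra $D$ has {\bf rank at most $r$} if the following holds. For every tracial von Neumann algebra $N$, every non-zero projection $p\in D\ot N$ and all commuting subfactors $R_0,\dots,R_r\subset p(D\ot N)p$, there is an $i$ such that $p(\BB(L^2(D))\ot N)p$ admits an $R_i$-central state.
\end{definition}

Taking $N=\mathbb C$, we see that such an algebra contains at most $r$ commuting non-amenable subfactors. The next statement is the main result of the paper.

\begin{main}\label{C}
Let $\Gamma$ be a countable icc group which is properly proximal or has property {\rm (T)}. If $L(\Gamma)$ has rank at most $r<\infty$, then $\Gamma$ is tensor rigid. Moreover, $\Gamma$ is in a unique way a product $\Gamma_1\times\dots\times\Gamma_k$ with every $L(\Gamma_i)$ a prime II$_1$ factor, and $k\leq r$.
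\end{main}

Theorem \ref{A} follows from Theorem \ref{C} and a higher rank version, with coefficients, of Ozawa's solidity theorem.

\begin{main}\label{D}
Let $\Lambda$ be a model group of depth $r$ and $B\rtimes\Lambda$ a cocycle crossed product with $B$ amenable. Then every von Neumann subalgebra of a corner of $B\rtimes\Lambda$ has rank at most $r$.
\end{main}

The method also applies to factors with no underlying group. Two tensor product decompositions are called {\it equivalent} if they agree up to amplification and unitary conjugacy. Isono and Marrakchi proved that a full factor has at most countably many inequivalent decompositions \cite{IM22}. There can be infinitely many, even for a property (T) factor \cite{PT26}.

\begin{main}\label{E}
Let $M$ be a full II$_1$ factor of rank at most $r<\infty$.
\begin{enumerate}
\item Up to equivalence, $M$ has at most $2^r$ decompositions $M=P\ot Q$.
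\item Let $M=P\ot Q=A\ot B$ be two decompositions, and let $\sigma$ be the automorphism of $M\ot M$ which exchanges the two copies of $B$. Then $\sigma$ maps the decomposition $(P\ot P)\ot(Q\ot Q)$ to an equivalent one.
\end{enumerate}
\end{main}

For example, Theorem \ref{E} applies to every full subfactor of $L^\infty(X)\rtimes\mathrm{SL}_d(\mathbb Z)$, for any probability measure preserving action. Statement (2) is what the existence of a common refinement of the two decompositions would imply. We prove that such a refinement exists only for the group factors of Theorem \ref{C}. We also do not know whether the factors of all CAT(0) groups have finite rank.

\subsection{Comments on the proof of Theorem \ref{C}}
Write $M=L(\Gamma)=P\ot Q$ and let $\Delta(u_g)=u_g\otimes u_g$ be the comultiplication, whose use in this context goes back to \cite{PV10}. The goal is to prove that
\begin{equation}\label{goal}
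\Delta(P)\prec M\ot P\qquad\text{and}\qquad\Delta(Q)\prec M\ot Q.
\end{equation}
Given \eqref{goal}, the direct product decomposition comes from Ioana's ultrapower technique \cite{Io12} and the last step of \cite{DHI19}.

We obtain \eqref{goal} by counting. Roughly speaking, let $s(D)$ be the largest number of commuting rigid subfactors of an algebra $D\ot N$, none of which embeds into $N$. Because $N$ is arbitrary, this number is additive: $s(M)=s(P)+s(Q)$. So in a family which realizes $s(M)$, each member is unbounded in exactly one of the two directions $P$ and $Q$. Applying $\Delta$ to such a family produces another one. If $\Delta(P)$ were unbounded in the direction of $Q$, we could add it to the $s(Q)$ members that already are, and this would contradict the definition of $s(Q)$.

For property (T) groups this argument works as stated. For properly proximal groups we run a dual argument, in which $M$ is embedded into a tensor product and we count the tensor factors in which it is unbounded. In both cases, geometry enters only through the finiteness of the count.

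\subsection{Organization of the paper}
Section 2 contains preliminaries. In Section 3 we bound the rank. Sections 4 and 5 contain the two counting arguments, and Section 6 derives a direct product decomposition from \eqref{goal}. The main results are assembled in Section 7.

\section{Preliminaries}

\subsection{Terminology}
Tracial von Neumann algebras have separable predual, and their traces are denoted by $\tau$. Cocycle actions preserve the trace. We let $\M$ act on $L^2(\M)$ on the left and write $\rho(x)\xi=\xi x$ for the right action. A state $\varphi$ is {\it $R$-central} if $\varphi(ax)=\varphi(xa)$ for all $a\in R$ and all $x$. States and conditional expectations need not be normal.

Rank does not change on passing to the opposite algebra. It does not increase on passing to a subalgebra $D\subset q\mathcal Dq$. Indeed, the $D$-module $qL^2(\mathcal D)$ embeds into $L^2(D)\otimes\ell^2$. Compression gives a normal, $D$-bimodular, unital completely positive (ucp) map $\BB(L^2(D))\to q\BB(L^2(\mathcal D))q$, and central states can be pulled back along its tensor product with $\id_N$.

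\subsection{Intertwining-by-bimodules}
Let $R\subset p\M p$ and $N\subset\M$ be von Neumann subalgebras, and let $\mathcal G\subset\U(R)$ be a group generating $R$. By Popa's theorem \cite[Theorem 2.1 and Corollary 2.3]{Po06}, the following are equivalent, and we then write $R\prec N$.
\begin{itemize}
\item There are $m\geq1$, a normal $*$-homomorphism $\theta:R\to\mathbb M_m(N)$ and a non-zero partial isometry $v\in\mathbb M_{m,1}(\M)p$ with $vx=\theta(x)v$ for all $x\in R$.
\item The bimodule $pL^2(\langle\M,e_N\rangle)p$ has a non-zero $R$-central vector.
\item No sequence $u_n\in\mathcal G$ satisfies $\|E_N(au_nb)\|_2\to0$ for all $a,b\in\M$.
\end{itemize}
We call $(\theta,v)$ an {\it intertwiner}. We write $R\prec^sN$ if $Rq\prec N$ for every non-zero projection $q\in R'\cap p\M p$.

Assume now that $\M=D\ot N$, so that $\langle\M,e_N\rangle=\BB(L^2(D))\ot N$. Below, $e$ ranges over the finite rank projections on $L^2(D)$ with range in $D$, and we write $e$ also for $e\otimes1$. A norm bounded set $\mathcal S\subset\M$ is {\bf tight in $D$} if
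$$\inf_e\,\sup_{x\in\mathcal S}\|x-e(x)\|_2=0.$$
A norm bounded sequence $x_n\in\M$ {\bf escapes in $D$} if $\|e(x_n)\|_2\to0$ for every $e$.

Both properties are preserved under left and right multiplication by fixed elements of $\M$. This is clear for elementary tensors and follows in general from Kaplansky's theorem. Since $e(x)=\sum_id_i\otimes x_i$ with $d_i\in D$ fixed and $\|x_i\|\leq\|x\|$, the product of two tight sets is tight. A set is tight in $D_1\ot D_2$ if and only if it is tight in $D_1$ and in $D_2$. A sequence which escapes in $D_1$ escapes in $D_1\ot D_2$.

We say that $R$ is {\it tight in $D$} if its unit ball is. We say that $R$ {\it escapes in $D$} if $R\nprec N$, that is, if $\mathcal G$ contains a sequence which escapes in $D$.

\begin{lemma}\label{split}
Let $R\subset p\M p$, where $\M=D\ot N$.
\begin{enumerate}
\item There is a unique projection $z\in R'\cap p\M p$ such that $Rz$ is tight and $R(p-z)$ escapes in $D$. It commutes with the normalizer of $R$. For a projection $q\in R'\cap p\M p$, the algebra $Rq$ is tight if and only if $q\leq z$, and escapes if and only if $q\leq p-z$.
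\item If $R$ is tight, there are intertwiners $(\theta,v)$ with $\|p-v^*v\|_2$ arbitrarily small. In particular, $R\prec^sN$.
\item If $\mathcal G$ is tight, then so is $R$. In particular, two commuting tight subalgebras of $p\M p$ generate a tight subalgebra.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a maximal family of intertwiners $(\theta_i,v_i)$ whose supports $v_i^*v_i$ are mutually orthogonal, and put $z=\sum_iv_i^*v_i$. Then $R(p-z)$ escapes, by maximality. The formula $xv_i^*v_i=v_i^*\theta_i(x)v_i$ shows that $Rz$ is tight.

Suppose that $Rq_1$ is tight and that $u_nq_2$ escapes, where $u_n\in\U(R)$ and $q_1,q_2\in R'\cap p\M p$ are projections. Then $u_nq_1q_2=q_1u_nq_2$ is tight, escapes and has constant $\|\cdot\|_2$-norm. Hence $q_1q_2=0$. This gives the last assertion of (1) and the uniqueness of $z$, which in turn gives its invariance. For (2), take finite direct sums of the $(\theta_i,v_i)$. For (3), note that $\mathcal G(p-z)$ is tight and contains an escaping sequence, so $z=p$.
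\end{proof}

The next lemma says that a tight tensor factor may be replaced by an independent copy of itself.

\begin{lemma}\label{fresh}
Let $P$ be a II$_1$ factor and $j:P\ot Q\to T\ot F$ a normal, possibly non-unital, $*$-homomorphism such that $j(P)$ is tight in $T$. Put
$$\tilde j=\id_P\otimes j|_Q:P\ot Q\to P\ot T\ot F.$$
If $x_n\in P\ot Q\ot N$ is a bounded sequence and $(j\otimes\id)(x_n)$ escapes in $T$, then $(\tilde j\otimes\id)(x_n)$ escapes in $T$.
\end{lemma}

\begin{proof}
We omit $N$ from the notation. Given $\varepsilon>0$, choose $\theta:P\to\mathbb M_m(F)$ and $v$ with $vj(a)=\theta(a)v$ for $a\in P$ and $\|j(1)-v^*v\|_2<\varepsilon$. Let $F_0=\theta(P)'\cap\theta(1)\mathbb M_m(F)\theta(1)$. Then $vj(Q)v^*\subset T\ot F_0$. Since $P$ is a factor, $\alpha(a\otimes y)=\theta(a)y$ defines a trace preserving embedding of $P\ot T\ot F_0$ into $T\ot\mathbb M_m(F)$. It commutes with the finite rank projections on $L^2(T)$, and
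$$\alpha\big((1\otimes v)\tilde j(x)(1\otimes v^*)\big)=vj(x)v^*\qquad\text{for all }x.$$
So $(1\otimes v^*v)\tilde j(x_n)(1\otimes v^*v)$ escapes in $T$. It is within $2\varepsilon\|x_n\|$ of $\tilde j(x_n)$ in $\|\cdot\|_2$, and $\varepsilon$ is arbitrary.
\end{proof}

\subsection{Fullness, property (T) and proper proximality}\label{SS:full}
If $T$ is a full II$_1$ factor, then by \cite[Theorem 2.1]{Co76} there are $a_1,\dots,a_l\in\U(T)$ and $C>0$ such that
\begin{equation}\label{gap}
\|x-E_N(x)\|_2^2\leq C\sum_{i=1}^l\|[a_i,x]\|_2^2\qquad\text{for all $N$ and all }x\in T\ot N.
\end{equation}
Tensor factors and finite tensor products of full factors are full.

If a II$_1$ factor has property (T), then each of its bimodules with almost central unit vectors has a non-zero central vector. Property (T) implies fullness, passes to tensor factors, and holds for $L(\Gamma)$ when $\Gamma$ is an icc property (T) group \cite{CJ85,Po86}.

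Let $\mathbb S(\Gamma)$ be the algebra of all $f\in\ell^\infty(\Gamma)$ such that $f(s\,\cdot)-f\in c_0(\Gamma)$ for every $s\in\Gamma$. The group $\Gamma$ is {\it properly proximal} if $\mathbb S(\Gamma)$ has no state invariant under right translations. This is \cite[Theorem 4.3]{BIP21}, with left and right exchanged. Such a group is not inner amenable \cite{BIP21}, so $L(\Gamma)$ is full when $\Gamma$ is icc \cite{Ef75}.

\subsection{The comultiplication}
Let $M=L(\Gamma)$ with $\Gamma$ icc. Define $\Delta_m:M\to M^{\ot m}$ by $\Delta_m(u_g)=u_g^{\otimes m}$, and put $\Delta=\Delta_2$. We keep this notation for $\Delta_m\otimes\id_N$. If $m\geq2$, $x=\sum_gu_g\otimes x_g\in M\ot N$ and an operator $e\in\BB(L^2(M))$ acts on the last copy of $M$, then
\begin{equation}\label{stat}
\|e(\Delta_m(x))\|_2^2=\sum_{g\in\Gamma}\|x_g\|_2^2\,\|e(u_g)\|_2^2.
\end{equation}
Also, for every homomorphism $\pi:\Gamma\to\U(\M)$ we have
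\begin{equation}\label{icc}
\{\pi(g)\otimes u_g\mid g\in\Gamma\}'\cap(\M\ot M)\subset\M\otimes1.
\end{equation}
Indeed, if $\sum_hx_h\otimes u_h$ lies in the left hand side, then $h\mapsto\|x_h\|_2$ is constant on conjugacy classes.

\section{From stratified compactifications to finite rank}

Ozawa's proof of solidity uses a compactification on whose boundary right translations act trivially (see \cite[Chapter 15]{BO08}). In higher rank, right translations only preserve each boundary component. The resulting invariance of partial flags was exploited in \cite{BIP21}. Here we work with the components themselves and descend through the strata, using one commuting subfactor at each step.

\subsection{Definition and examples}

\begin{definition}
A {\bf stratified compactification of depth $r$} of a locally compact group $G$ is a compact metrizable $G$-space $Z$ with a point $o\in Z$ and a partition $Z=Z_0\sqcup\dots\sqcup Z_r$ into invariant sets, subject to the following conditions.
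\begin{enumerate}
\item[(S1)] The action is topologically amenable, and each $Z_{\geq k}=Z_k\cup\dots\cup Z_r$ is closed.
\item[(S2)] To each $z\in Z_k$ are attached a Radon measure $\lambda_z$ and a probability measure $m_z\leq\lambda_z$ on $Z_k$, in a Borel and equivariant way. For every compact $C\subset Z_k$, we have $\sup_{z\in Z_k}\lambda_z(C)<\infty$, and the measures $m_z$, $z\in C$, are supported in a common compact subset of $Z_k$.
\item[(S3)] If $g_n,t\in G$, $g_no\to z$ and $g_nto\to z'$, then $\lambda_z=\lambda_{z'}$.
\end{enumerate}
\end{definition}

\begin{example}\label{examples}
(1) A bi-exact group $\Lambda$ has a metrizable equivariant compactification $Z$ which is amenable and small at infinity \cite[Section 15.2]{BO08}. Take $Z_0=\Lambda$, $Z_1=Z\setminus\Lambda$ and $m_z=\delta_z$. Let $\lambda_z$ be the counting measure of $\Lambda$ for $z\in Z_0$, and $\delta_z$ for $z\in Z_1$. The depth is $1$.

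(2) Let $G=\mathrm{SL}_{r+1}(\mathbb R)$, let $\Omega$ be the space of full flags and $o$ its rotation invariant probability measure. Let $Z$ be the closure of $Go$ in $\mathrm{Prob}(\Omega)$. This is the maximal Furstenberg compactification, described in \cite[Chapter IV]{GJT98}. It is the disjoint union, over all partial flags $F$, of the symmetric spaces $X_F$ of the semisimple parts of the corresponding Levi factors. The support of a measure in $X_F$ is the set of full flags refining $F$.

Let $Z_k$ be the union of the $X_F$ for which $F$ consists of $k$ proper non-zero subspaces. Then $Z_{\geq k}$ is closed, and a compact subset of $Z_k$ meets the spaces $X_F$ in sets of uniformly bounded diameter. For $z\in X_F$, let $\lambda_z$ be the volume of $X_F$, normalized so that unit balls have measure $1$, and let $m_z$ be its restriction to the unit ball around $z$. The action on $\Omega$ is amenable, hence so is the action on $\mathrm{Prob}(\Omega)$. Finally, $c^{-1}o\leq to\leq c\,o$ for a constant $c=c(t)$. So the limits in (S3) have the same support and lie in the same $X_F$. The depth is $r$.

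(3) The construction in (2) applies to an affine building of dimension $r$ as in Definition \ref{F}. Now $\Omega$ is the space of chambers at infinity and $Z$ is the closure of the set of harmonic measures of special vertices. By \cite{RT21}, $Z$ is the closure of the special vertices in the polyhedral compactification. It is the disjoint union, over the simplices $F$ at infinity (including the empty one), of the sets $X_F$ of special vertices of the transversal buildings, and a measure in $X_F$ has the residue of $F$ as its support. We let $Z_k$ correspond to the simplices with $k$ vertices, $\lambda_z$ be the counting measure of $X_F$, and $m_z=\delta_z$. The transversal buildings are uniformly locally finite, which gives (S2). Amenability is proved in \cite{Le10}.

(4) If $Z$ and $Z'$ are stratified compactifications of $G$ and $G'$, then $Z\times Z'$ is one of $G\times G'$, with strata $\bigsqcup_{i+j=k}Z_i\times Z_j'$ and the product measures. Note that each $Z_i\times Z_j'$ is open and closed in its stratum. A stratified compactification of $G$ is also one of any closed subgroup. Thus a model group of depth $r$ has a stratified compactification of depth $r$.
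\end{example}

\begin{theorem}\label{bound}
If a countable group $\Lambda$ has a stratified compactification of depth $r$, then $L(\Lambda)$ has rank at most $r$.
\end{theorem}

\subsection{Two lemmas on equivariant maps}
For the rest of this section, put $\M=L(\Lambda)\ot N$ and $\HH=L^2(\M)p$. Let $\X\subset\BB(\HH)$ be the commutant of the left action of $N$. The inclusion $\rho(p\M p)\subset\X$ is anti-isomorphic to $p\M p\subset p(\BB(\ell^2(\Lambda))\ot N)p$, and $\rho(p\M p)$ consists of the elements of $\X$ which commute with all $u_g$. For a locally compact $\Lambda$-space $Y$, an {\it equivariant map} is a positive linear map $\theta:C_c(Y)\to\X$ with $\theta(g\cdot f)=u_g\theta(f)u_g^*$. Let $R\subset p\M p$ be a von Neumann subalgebra.

\begin{lemma}\label{amen}
Let $Z$ be a compact amenable $\Lambda$-space. If there is a non-zero equivariant map $\theta:C(Z)\to\X$ whose range commutes with $\rho(R)$, then $\X$ has a $\rho(R)$-central state.
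\end{lemma}

\begin{proof}
Let $\theta=V^*\pi(\cdot)V$ be the minimal Stinespring dilation. It carries a covariant unitary representation $U$ of $\Lambda$, and a representation of $\mathcal E=C^*(N,\rho(R))$ which commutes with $\pi$ and $U$. The operator $V$ intertwines the actions of $\Lambda$ and of $\mathcal E$. The full crossed product $A=C(Z)\rtimes\Lambda$ is nuclear, so we obtain a representation of $A\otimes_{\min}\mathcal E$. Extend it to a ucp map on $A\otimes_{\min}\BB(\HH)$ by Arveson's theorem. Its restriction is an $\mathcal E$-bimodular ucp map $\Psi_0:\BB(\HH)\to U(\Lambda)'$.

Put $\Psi=V^*\Psi_0(\cdot)V$. For $x\in\X$, the operator $\Psi(x)$ commutes with $N$ and with all $u_g$, so it belongs to $\rho(p\M p)$. Therefore $x\mapsto\langle\Psi(x)p,p\rangle$ is a $\rho(R)$-central positive functional on $\X$. It is non-zero because $\Psi(1)=\theta(1)\neq0$.
\end{proof}

\begin{lemma}\label{fixed}
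Let $\theta_0\leq\Theta$ be equivariant maps on $C_c(Y)$. Assume that $\theta_0$ is contractive and that the range of $\Theta$ commutes with $\rho(R)$. Then the point-weak closed convex hull $\mathcal C$ of $\{\mathrm{Ad}(\rho(u))\circ\theta_0\mid u\in\U(R)\}$ contains a map whose range commutes with $\rho(R)$.
\end{lemma}

\begin{proof}
The set $\mathcal C$ is compact and convex, and consists of contractive equivariant maps $\theta\leq\Theta$. It suffices to find a lower semicontinuous, strictly convex, $\U(R)$-invariant function on $\mathcal C$, since its unique minimizer is then fixed.

Let $\mathcal K$ be the Hilbert space obtained from $C_c(Y)\odot\HH$ and the form
$$\langle f\otimes\xi,f'\otimes\xi'\rangle=\langle\Theta(\overline{f'}f)\xi,\xi'\rangle.$$
It carries natural actions of $C_0(Y)$, $\Lambda$, $N$ and $\rho(R)$. The formula
$$\langle h(f\otimes\xi),f'\otimes\xi'\rangle=\langle\theta_h(\overline{f'}f)\xi,\xi'\rangle$$
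gives an affine, weakly continuous bijection $h\mapsto\theta_h$ from the operators $0\leq h\leq1$ on $\mathcal K$ which commute with $C_0(Y)$, $\Lambda$ and $N$, onto the equivariant maps dominated by $\Theta$. It respects conjugation by $\rho(\U(R))$. For $\theta_h\in\mathcal C$, define
$$q(\theta_h)=\sup_f\|h(f\otimes p)\|^2=\sup_f\langle\theta_{h^2}(f^2)p,p\rangle,$$
where $f\in C_c(Y)$ and $0\leq f\leq1$. Then $q$ is lower semicontinuous.

Since $h^2\leq h$, the operators $\theta_{h^2}(f^2)$ increase with $f$ to a contraction in $\X$. This limit commutes with all $u_g$, so it lies in $\rho(p\M p)$, and $q(\theta_h)$ is its trace. Hence $q$ is finite and $\U(R)$-invariant. As the suprema are monotone limits, the parallelogram law gives
$$q(\theta_h)+q(\theta_{h'})-2q(\theta_{(h+h')/2})=\tfrac12\sup_f\|(h-h')(f\otimes p)\|^2.$$
The vectors $f\otimes p$ are cyclic for the actions of $\Lambda$ and $N$, so the right hand side vanishes only if $h=h'$.
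\end{proof}

\subsection{Proof of Theorem \ref{bound}}
Let $R_0,\dots,R_r\subset p\M p$ be commuting subfactors. Assume by contradiction that, for every $k$, the algebra $\X$ has no $\rho(R_k)$-central state.

For $u\in\U(p\M p)$, view $\rho(u)$ as an isometry from $\HH$ into $L^2(\M)$. For $0\leq k\leq r+1$, let $\mathcal S_k$ be the point-weak closed convex hull of the ucp maps
$$\BB(L^2(\M))\to\BB(\HH),\qquad x\mapsto\rho(u)^*x\rho(u),\qquad u\in\U(R_0)\cdots\U(R_{k-1}),$$
where $u=p$ if $k=0$. Every $\Phi\in\mathcal S_k$ is bimodular over $\M$, and over $\rho(R_i)$ for $i\geq k$. Its restriction to $\rho(\M)$ is normal, because it takes values in $\rho(p\M p)$ and $\langle\Phi(\rho(x))p,p\rangle=\tau(px)$.

Let $f\in C(Z)$ act on $L^2(\M)=\ell^2(\Lambda)\otimes L^2(N)$ as multiplication by $g\mapsto f(go)$. The restriction of $\Phi$ to $C(Z)$ is an equivariant map. It is given by an operator valued measure on $Z$, so $\Phi(F)$ makes sense for bounded Borel functions $F$.

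\smallskip
{\bf Claim 1.} Let $k\leq r$ and $\Phi\in\mathcal S_k$. If $F(z)=F(z')$ whenever $\lambda_z=\lambda_{z'}$, then $\Phi(F)$ commutes with $\rho(R_k)$.

{\it Proof of Claim 1.} Write $\Phi=V^*\pi(\cdot)V$, and define $\pi(F)$ by Borel functional calculus. Fix $t\in\Lambda$. The functions $g\mapsto f(go,gto)$ give, through $\pi$, a representation of $C(Z\times Z)$. Its spectral measure is supported on the closure of $\{(go,gto)\mid g\in\Lambda\}$, on which $F(z)=F(z')$ by (S3). So $\pi(F)$ commutes with $\pi(\rho(u_t))$. It also commutes with $\pi(\rho(N))$.

On the closed span $\mathcal K_1$ of $\pi(\rho(\M))V\HH$, the representation $\pi$ of $\rho(\M)$ is normal. Hence the compression of $\pi(F)$ to $\mathcal K_1$ commutes with all of $\pi(\rho(\M))$. Since $\pi(\rho(a))V=V\rho(a)$ for $a\in R_k$, the claim follows. \hfill$\square$

\smallskip
{\bf Claim 2.} For each $0\leq k\leq r+1$ there is $\Phi\in\mathcal S_k$ whose measure is supported on $Z_{\geq k}$.

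{\it Proof of Claim 2.} This is trivial for $k=0$. Let $\Phi\in\mathcal S_k$ be as in the claim, with $k\leq r$. For $f\in C_c(Z_k)$ put
$$\theta_0(f)=\Phi\big(z\mapsto m_z(f)\big),\qquad\Theta(f)=\Phi\big(z\mapsto\lambda_z(f)\big),$$
both functions being extended by $0$ outside $Z_k$. By (S2) and Claim 1, Lemma \ref{fixed} applies with $R=R_k$. It yields a contractive equivariant map $\theta$ on $C_c(Z_k)$ whose range commutes with $\rho(R_k)$. Integrating against its operator valued measure extends $\theta$ to $C(Z)$. By Lemma \ref{amen} and our assumption, $\theta=0$.

Thus there is a net $\Psi_i$ of convex combinations of the maps $\mathrm{Ad}(\rho(u))$, $u\in\U(R_k)$, such that $\Psi_i\circ\theta_0\to0$. Let $\Phi'\in\mathcal S_{k+1}$ be a cluster point of $\Psi_i\circ\Phi$. Take $f\in C(Z)$ with $0\leq f\leq1$ and with support disjoint from $Z_{\geq k+1}$. Then $C=\mathrm{supp}(f)\cap Z_{\geq k}$ is a compact subset of $Z_k$. By (S2) there is $f'\geq0$ in $C_c(Z_k)$ with $m_z(f')\geq1$ for all $z\in C$. So $\Phi(f)\leq\theta_0(f')$, and therefore $\Phi'(f)=0$. \hfill$\square$

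\smallskip
For $k=r+1$, Claim 2 gives a unital measure supported on the empty set, a contradiction. \qed

\section{Counting commuting subfactors}

\subsection{Systems of rigid subfactors}
A II$_1$ subfactor $T\subset p\M p$ is called {\it split full} if $T$ is full and the $T$-bimodule $pL^2(\M)p$ is a multiple of $L^2(T)$. In this section, {\it rigid} means either ``with property (T)'' throughout or ``split full'' throughout. Both properties survive cutting by a non-zero projection of $T'\cap p\M p$, and tensoring $\M$ with another algebra. In the split full case, the following lemma is a variant of an argument from \cite{IM22}.

\begin{lemma}\label{rigid}
Let $D$ be a II$_1$ factor, $\M=D\ot N$, and $T\subset p\M p$ a rigid subfactor. If $p\langle\M,e_N\rangle p$ has a $T$-central state, then $T\prec N$.
\end{lemma}

\begin{proof}
By Day's convexity argument and the Powers--St{\o}rmer inequality, the bimodule $\mathcal K=pL^2(\langle\M,e_N\rangle)p$ has almost $T$-central unit vectors. We need a non-zero central vector. With property (T) this is immediate.

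Assume that $T$ is split full. Since $D'\cap\M=N$, the expectation $E_N$ is a pointwise $\|\cdot\|_2$-limit of convex combinations of the maps $\mathrm{Ad}(u)$, $u\in\U(D)$. As $\langle xe_Ny,e_N\rangle=\tau(E_N(x)y)$, the bimodule $L^2(\langle\M,e_N\rangle)$ is weakly contained in $L^2(\M)$. So the $T$-bimodule $\mathcal K$ is a representation of $C^*(T,\rho(T))\subset\BB(L^2(T))$. By \eqref{gap}, $0$ is isolated in the spectrum of $\sum_i|a_i-\rho(a_i)|^2$, and the corresponding spectral projection $e_0$ satisfies $(x-\rho(x))e_0=0$ for all $x\in T$. The almost central vectors show that $e_0\mathcal K\neq0$.
\end{proof}

\begin{definition}
Let $D$ be a II$_1$ factor. A {\bf system of size $n$ over $D$} is a family of commuting rigid subfactors $T_1,\dots,T_n\subset p(D\ot N)p$, for some $N$ and $p\neq0$, each of which escapes in $D$. We denote by $s(D)$ the supremum of the sizes of systems, and call a system of size $s(D)$ {\it optimal}.
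\end{definition}

By Lemma \ref{rigid}, $s(D)$ is at most the rank of $D$. A {\it corner} of a system is obtained by cutting it with a non-zero projection $q\leq p$ that commutes with all its members. It is again a system.

Let $M=P\ot Q$. A system over $M$ is {\it sorted} if each member is tight in $P$ or tight in $Q$. Its {\it type} is the set $J$ of indices $k$ such that $T_k$ is tight in $P$. By Lemma \ref{split}, $T_k$ escapes in $Q$ for $k\in J$, and escapes in $P$ for $k\notin J$.

\begin{lemma}\label{sort}
If $s(P)$ and $s(Q)$ are finite, then $s(M)=s(P)+s(Q)$. Every optimal system over $M$ has a sorted corner, and the type of a sorted optimal system has $s(Q)$ elements.
\end{lemma}

\begin{proof}
The tensor product of a system over $P$ and a system over $Q$ is a system over $M$. Thus $s(M)\geq s(P)+s(Q)$.

Conversely, take a system over $M$. The projections attached by Lemma \ref{split} to its members and to the directions $P$ and $Q$ lie in the center of the relative commutant of the system. After passing to a corner, each member is therefore tight or escaping in each of the two directions. Every member escapes in at least one of them. At most $s(P)$ members escape in $P$, and at most $s(Q)$ escape in $Q$. So the size is at most $s(P)+s(Q)$. If equality holds, no member escapes in both directions and both bounds are attained.
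\end{proof}

The members which are tight in $P$ can be moved so as to commute with $P$. This produces one more commuting subfactor.

\begin{lemma}\label{add}
Let $M=P\ot Q$ with $P\subset M$ rigid, and let $T_1,\dots,T_b\subset p(M\ot N)p$ be commuting rigid subfactors which are tight in $P$. Let $\pi:M\to D\ot N_1$ be a unital embedding, which in the split full case we assume to be an isomorphism. Write $\pi$ also for $\pi\otimes\id_N$. Assume that
\begin{enumerate}
\item there is a non-zero projection $q\leq\pi(p)$, commuting with all $\pi(T_k)$, such that every $\pi(T_k)q$ escapes in $D$, and
\item $\pi(P)$ escapes in $D$.
\end{enumerate}
Then $s(D)\geq b+1$.
\end{lemma}

\begin{proof}
The algebra $T=T_1\vee\dots\vee T_b$ is tight in $P$. By Lemma \ref{split}(2), there is an intertwiner $(\theta,v)$ with $\theta:T\to\mathbb M_m(Q\ot N)$ and $\pi(v)q\neq0$. Note that $\theta(T)$ commutes with $P$. Let $w$ be the polar part of $\pi(v)q$. Then $w\pi(x)=\pi(\theta(x))w$ for $x\in T$, so $\pi(\theta(T_k))ww^*$ escapes in $D$ for every $k$. The projection
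$$f=\bigvee_{u\in\U(P)}\pi(u)ww^*\pi(u)^*$$
commutes with $\pi(P)$ and $\pi(\theta(T))$. By Lemma \ref{split}(1), every $\pi(\theta(T_k))f$ escapes in $D$. So does $\pi(P)f$.

It remains to see that these $b+1$ commuting subfactors are rigid. This is clear for property (T). In the split full case, let $L^2$ be the standard space of the ambient algebra. It is a multiple of $L^2(P)$ as a $P$-bimodule. As a $T_k$-bimodule, $fL^2f$ is spanned by the subspaces $\pi(u)ww^*L^2ww^*\pi(u')$, with $u,u'\in\U(P)$, and each of these is a multiple of $L^2(T_k)$.
\end{proof}

\subsection{Two applications}

\begin{proposition}\label{T}
Let $\Gamma$ be an icc property {\rm (T)} group such that $M=L(\Gamma)$ has finite rank. If $M=P\ot Q$, then $\Delta(P)\prec M\ot P$.
\end{proposition}

\begin{proof}
Here rigid means with property (T). By \eqref{stat}, the image under $\Delta$ of a system over $M$ is a system over the last copy of $M$. Start with a sorted optimal system, apply $\Delta$ and pass to a sorted corner, using Lemma \ref{sort}. Repeat this, always applying $\Delta$ to the last copy of $M$. There are finitely many types, so some type $J$ occurs twice.

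We thus find a sorted optimal system $(T_k)$ of type $J$, an integer $m\geq2$ and a corner $(\Delta_m(T_k)q)$ which has type $J$ with respect to the last copy of $M$. For $k\in J$, the factor $T_k$ is tight in $P$ and $\Delta_m(T_k)q$ escapes in the last copy of $Q$. Since $|J|=s(Q)$, Lemma \ref{add} shows that $\Delta_m(P)$ does not escape in the last copy of $Q$. By \eqref{stat}, neither does $\Delta(P)$.
\end{proof}

\begin{proposition}\label{type}
Let rigid mean split full, and let $M$ be a full II$_1$ factor with $s(M)<\infty$. If an optimal system over $M$ is sorted, with the same type, for two decompositions $M=P\ot Q=P_1\ot Q_1$, then these decompositions are equivalent.
\end{proposition}

\begin{proof}
Let $J$ be the common type. The members indexed by $J$ are tight in $P$ and escape in $Q_1$, and $|J|=s(Q_1)$. Lemma \ref{add}, with $\pi=\id$ and $D=Q_1$, gives $P\prec P_1$. By symmetry, $P_1\prec P$. By \cite[Proposition 12]{OP04}, after amplification and unitary conjugacy we have $P\subset P_1$. Then $P_1=P\ot A$ for a subfactor $A\subset Q$, by \cite[Theorem A]{Ge96}. Since $P_1\prec P$, the factor $A$ is finite dimensional, and it is absorbed by a further amplification.
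\end{proof}

\section{Counting couplings of properly proximal factors}

Throughout this section, $\Gamma$ is an icc properly proximal group and $M=L(\Gamma)$ has finite rank. The comultiplication does not preserve split full subfactors, so the argument of Section 4 does not apply directly. We replace systems with the following objects, which are close to the von Neumann couplings of \cite{IPR24}.

\begin{definition}
Let $\mathcal D$ and $S$ be finite factors. A {\bf coupling} is a unital trace preserving embedding $j:\mathcal D\to S\ot F$, with $F$ a tracial von Neumann algebra, such that $d\otimes f\mapsto j(d)(1\otimes f)$ extends to a unitary
\begin{equation}\label{unitary}
L^2(\mathcal D)\otimes L^2(F)\to L^2(S\ot F).
\end{equation}
\end{definition}

Identity maps are couplings, with $F=\mathbb C$, and tensor products of couplings are couplings. If $j:M\ot D_0\to S\ot F$ is a coupling, then so is
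$$j^\Delta:M\ot D_0\to S\ot(F\ot M),\qquad j^\Delta(u_g\otimes d)=j(u_g\otimes d)\otimes u_g.$$
Indeed, for orthonormal bases $(d_i)$ of $D_0$ and $(f_l)$ of $F$, the vectors $j(u_g\otimes d_i)f_l\otimes u_{gh}$ form an orthonormal basis.

\begin{definition}
Let $D$ be a II$_1$ factor. A {\bf test of size $n$ for $D$} consists of a coupling
$$j:D\ot D_0\to S\ot F,\qquad S=T_0\ot T_1\ot\dots\ot T_n,$$
and a non-zero projection $z\in S\ot F$ commuting with the range of $j$, such that for every $1\leq k\leq n$, the factor $T_k$ is isomorphic to a tensor factor of $M$ and $j(D)z$ escapes in $T_k$. The finite factors $D_0$ and $T_0$ are arbitrary. We denote by $t(D)$ the supremum of the sizes of tests.
\end{definition}

The proof of the next lemma treats commutators at infinity in the manner of \cite{BIP21,DKP23}.

\begin{lemma}\label{tests}
If $D$ has rank at most $r$, then $t(D)\leq r$.
\end{lemma}

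\begin{proof}
Assume that $(j,z)$ is a test of size $r+1$, and put $N=D_0^{\rm op}\ot F$. Use \eqref{unitary} to identify $L^2(S\ot F)$ with $L^2(D)\otimes L^2(D_0)\otimes L^2(F)$. The commutant of $j(D\ot D_0)$ and $\rho(F)$ is then $D^{\rm op}\ot N$, and it contains $z$ and $\rho(S)$. The commutant of $j(D_0)$ and $\rho(F)$ is $\BB(L^2(D))\ot N$. Apply Definition \ref{rank} to the commuting subfactors $\rho(T_k)z$. For one of the factors $T=T_k$ we obtain a $\rho(T)z$-central state $\varphi$ on $\X=z(\BB(L^2(D))\ot N)z$.

Write $M=T\ot T^c$ and $S\ot F=T\ot F_1\subset M\ot F_1$, where $F\subset F_1$. Choose unitaries $y_n\in j(D)z$ which escape in $T$. As elements of $M\ot F_1$, they escape in $M$.

Let $\mathcal V$ be the set of all $x\in\BB(L^2(M))$ such that
\begin{equation}\label{small}
\langle[x\otimes1,c]\xi_n,\eta_n\rangle\to0
\end{equation}
for every $c\in M\ot F_1$ and all sequences $\xi_n,\eta_n\in M\ot F_1$ which escape in $M$. This is an operator system and a $\rho(M)$-bimodule. It contains $\mathbb S(\Gamma)$. Indeed, for $x\in\mathbb S(\Gamma)$ the commutators $[x,u_g]$ are compact, which gives \eqref{small} for $c\in\mathbb C\Gamma\odot F_1$. The general case follows, since the absolute value of the left hand side of \eqref{small} is at most $2\|x\|\,\|c\|_2\,\|\xi_n\|\,\|\eta_n\|$, with $\|\cdot\|$ the operator norm.

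Fix a free ultrafilter $\omega$ and define a unital positive map $\Theta:\mathcal V\to\BB(zL^2(S\ot F))$ by
$$\langle\Theta(x)a,b\rangle=\lim_{n\to\omega}\langle(x\otimes1)y_na,y_nb\rangle,\qquad a,b\in z(S\ot F).$$
The operator $\Theta(x)$ commutes with $\rho(F)$. It also commutes with $j(D_0)$, by \eqref{small} and because $j(D_0)$ commutes with $y_n$. So $\Theta(\mathcal V)\subset\X$. Moreover, $\Theta$ is $\rho(T)$-bimodular and $\Theta(\rho(c))=\rho(E_T(c))z$ for $c\in M$. Finally, the left and right actions of an element $c\in T^c$ agree on $T\ot F_1$. Hence \eqref{small} gives $\Theta(x\rho(c))=\Theta(\rho(c)x)$ for all $x\in\mathcal V$ and $c\in T^c$.

It follows that the state $\psi=\varphi\circ\Theta$ on $\mathcal V$ is central for $\rho(T)$ and $\rho(T^c)$, hence for the $*$-algebra that they generate. It restricts to the trace on $\rho(M)$. By the Cauchy--Schwarz inequality, applied to an extension of $\psi$ to $\BB(L^2(M))$, it is $\rho(M)$-central. So its restriction to $\mathbb S(\Gamma)$ is invariant under right translations. This contradicts proper proximality.
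\end{proof}

\begin{proposition}\label{PP}
If $M=P\ot Q$, then $\Delta(Q)\prec M\ot Q$.
\end{proposition}

\begin{proof}
By Lemma \ref{tests}, the numbers $a=t(P)$ and $b=t(Q)$ are finite. The tensor product of tests of these sizes for $P$ and for $Q$ is a test $(j,z)$ of size $a+b$ for $M$, where $j:M\ot D_0\to S\ot F$. For each $1\leq k\leq a+b$, Popa's theorem gives $g_n\in\Gamma$ such that $j(u_{g_n})z$ escapes in $T_k$. So $(j_1,z\otimes1)$, with $j_1=j^\Delta$, is again a test for $M$.

The projections attached by Lemma \ref{split} to $j_1(P)$ and $j_1(Q)$ and to the directions $T_k$ lie in the center of the relative commutant of the range of $j_1$. By \eqref{icc}, they lie in $(S\ot F)\otimes1$. After shrinking $z$, we may thus assume that each of $j_1(P)(z\otimes1)$ and $j_1(Q)(z\otimes1)$ is tight or escaping in each $T_k$. By Lemma \ref{split}(3), they are never both tight, and the first escapes for at most $a$ indices. So there is a set $J$ of $b$ indices such that
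\begin{equation}\label{J}
j_1(P)(z\otimes1)\text{ is tight in }T_k\quad\text{and}\quad j_1(Q)(z\otimes1)\text{ escapes in }T_k,\qquad k\in J.
\end{equation}

Let $\widetilde P$ be a new copy of $P$ and consider the coupling $j_2=\id_{\widetilde P}\otimes j_1$. We view its domain as $M\ot(P\ot D_0)$, where now $M=\widetilde P\ot Q$. Then we can form the coupling $j_2^\Delta$. Its range commutes with $z$, viewed in its target in the obvious way. For $x=\sum_gx_gu_g\in Q$ we have
$$j_2^\Delta(x)z=\sum_gx_g\,j_2(u_g)z\otimes u_g.$$

\smallskip
{\bf Claim.} The algebra $j_2^\Delta(Q)z$ escapes in $T_k$ for every $k\in J$.

{\it Proof of the claim.} By \eqref{J}, there are $x_n\in\U(Q)$ such that
$$j_1(x_n)(z\otimes1)=\sum_gx_{n,g}\,j(u_g)z\otimes u_g$$
escapes in $T_k$. A finite rank projection on $L^2(T_k)$ gives the same norm on this element as on
$$(j_1\otimes\id)(\Delta(x_n))(z\otimes1\otimes1)=\sum_gx_{n,g}\,j(u_g)z\otimes u_g\otimes u_g,$$
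so the latter escapes in $T_k$ as well. By \eqref{J}, Lemma \ref{fresh} applies to the homomorphism $j_1(\cdot)(z\otimes1)$ on $M$ and to the sequence $\Delta(x_n)$. Its conclusion is that $j_2^\Delta(x_n)z$ escapes in $T_k$. \hfill$\square$

\smallskip
Now let $e$ be a finite rank projection on $L^2(\widetilde P)$. Since $Q$ is a factor, $\|e(j_2(u_g)z)\|_2^2=\tau(z)\|e(u_g)\|_2^2$. By \eqref{stat}, we get
$$\|e(j_2^\Delta(x)z)\|_2^2=\tau(z)\,\|e(\Delta(x))\|_2^2,\qquad x\in Q,$$
where on the right $e$ acts on the last copy of $P$. Suppose that $\Delta(Q)\nprec M\ot Q$. Then $j_2^\Delta(Q)z$ escapes in $\widetilde P$. Together with the claim, this makes $(j_2^\Delta,z)$ a test of size $b+1$ for $Q$, a contradiction.
\end{proof}

\section{From the comultiplication to product decompositions}

Let $\Gamma$ be icc and $M=L(\Gamma)$. We use two results from \cite{DHI19}. The first is a form of Ioana's ultrapower technique \cite{Io12}, and the second builds on \cite{CdSS16}.

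\begin{theorem}[{\cite[Theorems 4.1 and 6.1]{DHI19}}]\label{DHI}
\mbox{}
\begin{enumerate}
\item Let $P\subset M$ satisfy $\Delta(P)\prec M\ot P$. Then there is a decreasing sequence of subgroups $\Omega_k<\Gamma$ such that $P\prec L(\Omega_k)$ for all $k$, and $P'\cap M\prec L(\bigcup_kC_\Gamma(\Omega_k))$.
\item Let $M=P_1\ot P_2$. Assume that there are subgroups $\Sigma_i<\Gamma$ with $P_i\prec^sL(\Sigma_i)$ and $L(\Sigma_i)\prec^sP_i$ for $i=1,2$. Then the decomposition $M=P_1\ot P_2$ is equivalent to $L(\Gamma_1)\ot L(\Gamma_2)$, for some decomposition $\Gamma=\Gamma_1\times\Gamma_2$.
\end{enumerate}
\end{theorem}

In \cite{DHI19} the passage from (1) to (2) uses relative strong solidity. We use spectral gap instead.

\begin{proposition}\label{product}
Assume that $M=P_1\ot P_2$ is full and that $\Delta(P_i)\prec M\ot P_i$ for $i=1,2$. Then the conclusion of Theorem \ref{DHI}(2) holds.
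\end{proposition}

\begin{proof}
By symmetry, it is enough to construct $\Sigma_1$. Apply Theorem \ref{DHI}(1) to $P_1$, and put $C_k=C_\Gamma(\Omega_k)$. Since $P_1$ is regular in the factor $M$, we have $P_1\prec^sL(\Omega_k)$ for all $k$, by \cite[Lemma 2.4(3)]{DHI19}.

\smallskip
{\bf Claim 1.} $L(\Omega_k)\prec P_1$ for all large $k$.

{\it Proof of Claim 1.} Take an intertwiner $(\theta,v)$ with $\theta:P_2\to\mathbb M_m(L(\bigcup_kC_k))$. For $h\in\Gamma$ put $y_h=v^*u_hv\in M$, where $u_h$ acts diagonally. If $a\in P_2$ and $h\in\Omega_k$, then
$$\|[a,y_h]\|_2=\|v^*[\theta(a),u_h]v\|_2\leq2\|\theta(a)-E_{\mathbb M_m(L(C_k))}(\theta(a))\|_2,$$
where matrices carry the trace $\mathrm{Tr}\otimes\tau$. By \eqref{gap} for the full factor $P_2$, there are numbers $\varepsilon_k\to0$ such that
\begin{equation}\label{near}
\|y_h\|_2^2\leq\|E_{P_1}(y_h)\|_2^2+\varepsilon_k\qquad\text{for all }h\in\Omega_k.
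\end{equation}
On the other hand, put $f=vv^*$ and $c=(\mathrm{Tr}\otimes\tau)(f)^2/m>0$. For any $h_1,\dots,h_n\in\Gamma$,
$$\frac1{n^2}\sum_{i,l=1}^n\|y_{h_i^{-1}h_l}\|_2^2=\Big\|\frac1n\sum_{i=1}^nu_{h_i}fu_{h_i}^*\Big\|_2^2\geq c.$$
If $L(\Omega_k)\nprec P_1$, Popa's criterion allows us to choose $h_1,\dots,h_n\in\Omega_k$ inductively so that $\|E_{P_1}(y_{h_i^{-1}h_l})\|_2^2\leq1/n$ for $i\neq l$. Then \eqref{near} gives $c\leq2/n+\varepsilon_k$ for every $n$. This is impossible once $\varepsilon_k<c$. \hfill$\square$

\smallskip
Fix such a $k$ and let $\Sigma_1=\Omega_k$.

\smallskip
{\bf Claim 2.} $L(\Sigma_1)\prec^sP_1$.

{\it Proof of Claim 2.} By \eqref{icc}, $\Delta(M)'\cap(M\ot M)=\mathbb C$. So Lemma \ref{split}(1) and the hypothesis show that $\Delta(P_1)$ is tight in $1\otimes P_2$. A set which is tight in $P_2$ is uniformly approximated in $\|\cdot\|_2$ by finite sums $\sum_ix_ib_i$, with $b_i\in P_2$ fixed and $x_i\in P_1$ bounded. Its image under $\Delta$ is therefore tight in $1\otimes P_2$.

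By Claim 1, there is a non-zero projection $z\in M$ such that $\{u_hz\mid h\in\Sigma_1\}$ is tight in $P_2$. Hence the elements $(u_h\otimes u_h)\Delta(z)$, $h\in\Sigma_1$, form a tight set in $1\otimes P_2$, and so do the elements $(1\otimes u_h)\Delta(z)$. Applying $\tau\otimes\id$, we see that $\{\tau(z)u_h\mid h\in\Sigma_1\}$ is tight in $P_2$. The claim follows from parts (3) and (2) of Lemma \ref{split}. \hfill$\square$

\smallskip
Theorem \ref{DHI}(2) now applies.
\end{proof}

\section{Proofs of main results}

\subsection{Proof of Theorem \ref{C}}
The factor $M=L(\Gamma)$ is full. Let $M=P_1\ot P_2$. Proposition \ref{T} or Proposition \ref{PP}, applied with both orders of the factors, gives $\Delta(P_i)\prec M\ot P_i$ for $i=1,2$. By Proposition \ref{product}, $\Gamma$ is tensor rigid.

A decomposition of $\Gamma$ into $k$ non-trivial factors gives a split full system of size $k$ over $M$. Thus $k\leq r$, by Lemma \ref{rigid}. Take a decomposition $\Gamma=\Gamma_1\times\dots\times\Gamma_k$ with $k$ maximal. As $\Gamma$ has trivial center, any two of its direct product decompositions have a common refinement. So every direct factor of $\Gamma$ has the form $\Gamma_I=\prod_{i\in I}\Gamma_i$.

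Suppose that $L(\Gamma_1)=P\ot Q$, with $P$ and $Q$ of type II$_1$. By tensor rigidity, an amplification of $P$ is unitarily conjugate to some $L(\Gamma_I)$. Since $P\subset L(\Gamma_1)$, we must have $I=\{1\}$. But then $L(\Gamma_1)\prec P$, which is impossible as $Q$ is diffuse. Hence all $L(\Gamma_i)$ are prime, and uniqueness follows from the description of the direct factors. \qed

\subsection{Proof of Theorem \ref{D}}
Since rank passes to subalgebras of corners, it suffices to treat $\mathcal D=B\rtimes\Lambda$. The coaction $\delta:\mathcal D\to L(\Lambda)\ot\mathcal D$, $\delta(bu_g)=u_g\otimes bu_g$, extends to a normal embedding
$$\delta:\langle\mathcal D,e_B\rangle\to\BB(\ell^2(\Lambda))\ot\mathcal D,\qquad u_gbe_Bu_h^*\mapsto e_{g,h}\otimes u_gbu_h^*.$$
As $B$ is amenable, there is a conditional expectation $E:\BB(L^2(\mathcal D))\to\langle\mathcal D,e_B\rangle$. For any $N$ we obtain a ucp map
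$$(\delta\otimes\id)\circ(E\otimes\id):\BB(L^2(\mathcal D))\ot N\to\BB(\ell^2(\Lambda))\ot\mathcal D\ot N$$
which extends $\delta\otimes\id$ on $\mathcal D\ot N$. Given commuting subfactors $R_0,\dots,R_r\subset p(\mathcal D\ot N)p$, apply Theorem \ref{bound} and Example \ref{examples} to their images in $L(\Lambda)\ot(\mathcal D\ot N)$. The resulting central state pulls back to the one we need. \qed

\subsection{Proofs of Theorem \ref{A} and Corollary \ref{B}}
Theorem \ref{A} is the combination of Theorems \ref{C} and \ref{D}. We check its hypotheses in the three cases of Corollary \ref{B}.

(1) The group $\Gamma$ is finitely generated, so it is a discrete subgroup of $\prod_{v\in S}\mathrm{GL}_d(K_v)$ for a finite set $S$ of places. An archimedean factor is a closed subgroup of $\mathrm{SL}_{2d+1}(\mathbb R)$. A non-archimedean factor is a closed subgroup of $\mathrm{SL}_{d+1}(K_v)$, which acts properly on its Bruhat--Tits building. Thus $\Gamma$ is an extension of a model group with finite kernel, and $\Gamma\in\mathscr F$.

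(2) Being icc, $\Gamma$ acts faithfully, so it is a model group. It is properly proximal by \cite{HHL23}. It is not a non-trivial direct product, since otherwise the building would split, by \cite[Theorem II.6.21]{BH99}.

(3) The product $\Lambda$ in question is a model group, and it is properly proximal by \cite{BIP21,HHL23}. So $\Gamma$ is properly proximal, by \cite{IPR24}. By \cite{Fu99}, $\Gamma$ and $\Lambda$ have stably orbit equivalent free actions. Hence $L(\Gamma)$ embeds into a corner of some $\mathbb M_m(L^\infty(Y))\rtimes\Lambda$. \qed

\subsection{Proof of Theorem \ref{E}}
Here rigid means split full. We have $s(M)\leq r$.

(1) Consider $2^r+1$ decompositions of $M$. Applying Lemma \ref{sort} repeatedly, we find an optimal system which is sorted for all of them. Two of the decompositions have the same type, so they are equivalent by Proposition \ref{type}.

(2) Take an optimal system over $M$ which is sorted for both $P\ot Q$ and $A\ot B$. By Lemma \ref{sort}, its tensor square is an optimal system over the full factor $M\ot M$. It is sorted for $(P\ot P)\ot(Q\ot Q)$, and each of its members $T$ is tight in $B\ot B$ or in $A\ot A$. Let $D$ be whichever of $P\ot P$ and $Q\ot Q$ the member $T$ is tight in. By Proposition \ref{type}, it is enough to show that $T$ is tight in $\sigma(D)$.

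The automorphism exchanging the two copies of $A$ also maps $D$ onto $\sigma(D)$. By symmetry, we may thus assume that $T$ is tight in $B\ot B$. Let $(\theta,v)$ be a corresponding intertwiner, so that $\theta(T)$ commutes with $B\ot B$ and is fixed pointwise by $\sigma$. The algebra $\theta(T)vv^*=vTv^*$ is tight in $D$. By Lemma \ref{split}(1), so is $\theta(T)f$, where $f$ is the supremum of the conjugates of $vv^*$ under $\U(B\ot B)$. As $f$ commutes with $B\ot B$, it is fixed by $\sigma$ and dominates $\sigma(vv^*)$. Therefore
$$\sigma(T)\sigma(v^*v)=\sigma(v)^*\theta(T)f\sigma(v)$$
is tight in $D$. By Lemma \ref{split}(2), $v^*v$ can be taken arbitrarily close to the unit of $T$. Hence $\sigma(T)$ is tight in $D$, that is, $T$ is tight in $\sigma(D)$. \qed

\begin{thebibliography}{CdSS16}
\bibitem[BCL19]{BCL19} U. Bader, P.-E. Caprace and J. L\'ecureux, {\it On the linearity of lattices in affine buildings and ergodicity of the singular Cartan flow}, J. Amer. Math. Soc. 32 (2019).
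\bibitem[BIP21]{BIP21} R. Boutonnet, A. Ioana and J. Peterson, {\it Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).
\bibitem[BH99]{BH99} M. Bridson and A. Haefliger, {\it Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[BO08]{BO08} N. Brown and N. Ozawa, {\it C$^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.
\bibitem[Ch26]{Ch26} I. Chifan, {\it Primeness for von Neumann algebras arising from negatively curved groups}, arXiv:2612.21612.
\bibitem[CdSS16]{CdSS16} I. Chifan, R. de Santiago and T. Sinclair, {\it W$^*$-rigidity for the von Neumann algebras of products of hyperbolic groups}, Geom. Funct. Anal. 26 (2016).
\bibitem[CN26]{CN26} I. Chifan and N. Vijayakumar Nair, {\it Structural results for twisted II$_1$ factors of product groups}, arXiv:2612.16171.
\bibitem[Co76]{Co76} A. Connes, {\it Classification of injective factors}, Ann. of Math. 104 (1976).
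\bibitem[CJ85]{CJ85} A. Connes and V. Jones, {\it Property T for von Neumann algebras}, Bull. London Math. Soc. 17 (1985).
\bibitem[DKP23]{DKP23} C. Ding, S. Kunnawalkam Elayavalli and J. Peterson, {\it Properly proximal von Neumann algebras}, Duke Math. J. 172 (2023).
\bibitem[DHI19]{DHI19} D. Drimbe, D. Hoff and A. Ioana, {\it Prime II$_1$ factors arising from irreducible lattices in products of rank one simple Lie groups}, J. Reine Angew. Math. 757 (2019).
\bibitem[Ef75]{Ef75} E. Effros, {\it Property $\Gamma$ and inner amenability}, Proc. Amer. Math. Soc. 47 (1975).
\bibitem[Fu99]{Fu99} A. Furman, {\it Orbit equivalence rigidity}, Ann. of Math. 150 (1999).
\bibitem[Ge96]{Ge96} L. Ge, {\it On maximal injective subalgebras of factors}, Adv. Math. 118 (1996).
\bibitem[Ge98]{Ge98} L. Ge, {\it Applications of free entropy to finite von Neumann algebras, II}, Ann. of Math. 147 (1998).
\bibitem[GJT98]{GJT98} Y. Guivarc'h, L. Ji and J. C. Taylor, {\it Compactifications of symmetric spaces}, Birkh\"auser, 1998.
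\bibitem[HHL23]{HHL23} C. Horbez, J. Huang and J. L\'ecureux, {\it Proper proximality in non-positive curvature}, Amer. J. Math. 145 (2023).
\bibitem[Io12]{Io12} A. Ioana, {\it Uniqueness of the group measure space decomposition for Popa's $\mathcal{HT}$ factors}, Geom. Funct. Anal. 22 (2012).
\bibitem[Io18]{Io18} A. Ioana, {\it Rigidity for von Neumann algebras}, Proceedings of the ICM, 2018.
\bibitem[IPR24]{IPR24} I. Ishan, J. Peterson and L. Ruth, {\it Von Neumann equivalence and properly proximal groups}, Adv. Math. 438 (2024).
\bibitem[IM22]{IM22} Y. Isono and A. Marrakchi, {\it Tensor product decompositions and rigidity of full factors}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem[Le10]{Le10} J. L\'ecureux, {\it Amenability of actions on the boundary of a building}, Int. Math. Res. Not. (2010).
\bibitem[OAI26]{OAI26} OpenAI, {\it Arithmeticity of twisted finite correspondences for lattices over local fields}, preprint, 2026, github.com/openai/math.
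\bibitem[Oz04]{Oz04} N. Ozawa, {\it Solid von Neumann algebras}, Acta Math. 192 (2004).
\bibitem[OP04]{OP04} N. Ozawa and S. Popa, {\it Some prime factorization results for type II$_1$ factors}, Invent. Math. 156 (2004).
\bibitem[Po83]{Po83} S. Popa, {\it Orthogonal pairs of $*$-subalgebras in finite von Neumann algebras}, J. Operator Theory 9 (1983).
\bibitem[Po86]{Po86} S. Popa, {\it Correspondences}, INCREST preprint, 1986.
\bibitem[Po06]{Po06} S. Popa, {\it Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. 165 (2006).
\bibitem[PV10]{PV10} S. Popa and S. Vaes, {\it Group measure space decomposition of II$_1$ factors and W$^*$-superrigidity}, Invent. Math. 182 (2010).
\bibitem[PV14]{PV14} S. Popa and S. Vaes, {\it Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. 694 (2014).
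\bibitem[PT26]{PT26} {\it Property (T) groups with arbitrarily long direct product decompositions}, arXiv:2612.06551.
\bibitem[RT21]{RT21} B. R\'emy and B. Trojan, {\it Martin compactifications of affine buildings}, arXiv preprint, 2021.
\end{thebibliography}

\end{document}
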